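\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}

\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}

\title[Exponentially large degree of irrationality]
{Unirational varieties with exponentially large degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $d=\prod p^{a_p}\geq2$ be an integer.
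We give explicit equations of a unirational variety of dimension
$1+2\max a_p+\sum a_p(p-1)$, defined over $\Q$, whose degree of irrationality over $\C$ is exactly $d$.
The product of this variety with any complex variety has degree of irrationality at least $d$.

In particular, the largest degree of irrationality of a rationally connected complex $n$-fold grows at least exponentially in $n$: it is at least $30^{\lfloor(n-1)/9\rfloor}$.
The growth is at least exponential even among the varieties which have unirational parametrizations of coprime degrees.
\end{abstract}

\maketitle

\section{Introduction}

The {\em degree of irrationality} $\irr X$ of an irreducible complex variety $X$ of dimension $n$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$.
The minimum of $\irr(X\times\PP^m)$ over all $m\geq0$ is the {\em stable degree of irrationality} of $X$.

The first invariant goes back to Heinzer and Moh \cite{HM}; see \cite{CM} for a survey.
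For curves it is the gonality.
For hypersurfaces of large degree, it is bounded from below in \cite{BDELU} by means of the positivity of the canonical bundle.

A rationally connected variety has no holomorphic forms of positive degree, and lower bounds are much harder to come by.
A very general quartic threefold has degree of irrationality $3$, by the theorem of Iskovskikh and Manin (see \cite{CM}).
The first rationally connected varieties with $\irr X\geq4$ were found by Chen and Stapleton \cite{CS}.
Using Koll\'ar's degeneration to positive characteristic \cite{Kollar}, they obtained a lower bound of order $\sqrt n$ for very general Fano hypersurfaces of dimension $n$ and fixed index.
Their method has been extended to complete intersections by Braune and Yoshino \cite{BY} and sharpened by Fiammengo \cite{Fiammengo}.
A Fano hypersurface has degree of irrationality at most $n$, and we know of no published lower bound for rationally connected varieties which is more than linear in the dimension.
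We are interested in the following problem.

\begin{problem}
\label{problem}
Can the degree of irrationality of a rationally connected variety be exponentially large in terms of its dimension?
Which values does it take on unirational varieties?
\end{problem}

The main result of this paper, the irrationality theorem (Theorem \ref{main}), answers both questions.
For every integer $d=\prod p^{a_p}\geq2$ it provides a unirational variety of dimension
$$
1+2\max_p a_p+\sum_p a_p(p-1)
$$
whose degree of irrationality and stable degree of irrationality are both equal to $d$.
Taking for $d$ a power of $30$, we get in every dimension $n\geq1$ a smooth projective unirational variety $X$ with
$$
\irr X=30^{\lfloor(n-1)/9\rfloor}
$$
(Corollary \ref{exponential}).
Note that $30^{1/9}>1.45$.

A variant of the construction (Theorem \ref{coprime}) gives a variety of dimension $6a+1$ and of stable degree of irrationality at least $2^a$ which has unirational parametrizations of degrees $2^a$ and $3^a$.
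Its smooth projective models have universally trivial group $\CH_0$.
So the obstruction we use does not come from unramified cohomology or from the failure of a decomposition of the diagonal.

The varieties of Theorem \ref{main} are cut out by norm equations
$$
N(u)=y+(1-y)\,\ell/h,
$$
where $\ell$ is a prime number and $h$ is a polynomial of large degree.
The lower bound is proved $\ell$-adically.
Let $Z$ be the hypersurface $h=0$ in characteristic $\ell$.
Where $h=\ell$, the equations have the solution $u=1$.
This gives a point $P$ of $X$, with values in a large valued field, which specializes to the generic point of $Z$.

Given a map $f:X\dashrightarrow\PP^n$ of degree $e$, we join $f(P)$ by a line to a point with constant coordinates.
Then we follow the preimage $P$ along the segment of Gauss norms of this line.
Its specialization cannot slide along $Z$, because no curve of small gonality passes through the generic point of $Z$.
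So it has to cross the region $|\ell|<|h|<1$.
This is the crossing theorem (Theorem \ref{crossing}).
In that region the equations reduce to $N(u)=y$ and force a division algebra of degree $d$ to split.
But the crossing point has degree at most $e$ over a field over which the algebra is still a division algebra.
Hence $e\geq d$.

Several ingredients have a long history.
Conic and quadric bundles defined by symbols have been a source of irrational unirational varieties since the work of Artin and Mumford \cite{AM} and of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.
Testing a variety at a point which specializes to the generic point of a degenerate one is the principle of the specialization method of Voisin \cite{Voisin}, Colliot-Th\'el\`ene and Pirutka \cite{CTP}, and Totaro \cite{Totaro}.
The intersections of the components of a special fibre, which correspond to regions such as $|\ell|<|h|<1$, enter the obstruction of Nicaise and Shinder \cite{NS}.
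The segment of Gauss norms belongs to the theory of Berkovich \cite{Berkovich}.
We prove the little that we need of this theory in \S\ref{segment}.

Two questions are left open.
We do not determine the true order of growth of the largest degree of irrationality, and we have not tried to optimize the base $30^{1/9}$.
Also, the degree of $h$ is much larger than the dimension, and our argument gives no exponential bound for Fano manifolds.

\section{Preliminaries}

We fix integers $s\geq1$ and $q\geq3$ and a prime $\ell$ not dividing $q$.
We write $k$ for an algebraic closure of $\F_\ell$ and $t=(t_1,\dots,t_{s+1})$ for the coordinates on $\A^{s+1}$.

A {\em valued field} is a field $H$ which is complete with respect to a non-trivial non-archimedean absolute value.
Its residue field is denoted by $\tilde H$.
An element is {\em integral} if its absolute value is at most $1$.
When we say that an element or a tuple of elements {\em reduces to} something, it is understood to be integral.
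A finite extension $H'/H$ is a valued field in a unique way, and $[\tilde H':\tilde H]\leq[H':H]$.

\subsection{A hypersurface without curves of small gonality}
\label{hypersurface}

Consider the product
\begin{equation}
\label{h}
h=\prod_{\zeta_1^q=\dots=\zeta_s^q=1}(t_{s+1}-\zeta_1\eta_1-\dots-\zeta_s\eta_s).
\end{equation}
It is a polynomial in $t_{s+1},\eta_1^q,\dots,\eta_s^q$ with integer coefficients.
Substituting $1-t_j^q$ for $\eta_j^q$, we regard $h$ as an element of $\Z[t]$.
It is monic in $t_{s+1}$.

The polynomials $1-t_j^q$, $j=1,\dots,s$, are square-free and pairwise coprime over $k$.
By Kummer theory, their $q$th roots $\eta_j$ generate a Galois extension of $k(t_1,\dots,t_s)$ with group $(\Z/q)^s$.
The $\eta_j$ are linearly independent over $k(t_1,\dots,t_s)$.
Therefore $\eta_1+\dots+\eta_s$ is a primitive element, and $h$ is its minimal polynomial.
In particular, $h$ is irreducible in $k[t]$.

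\begin{dfn}
We write $\kappa$ for the field of fractions of $k[t]/(h)$ and $z=(z_1,\dots,z_{s+1})\in\kappa^{s+1}$ for the image of $t$.
\end{dfn}

Thus $z_1,\dots,z_s$ are algebraically independent over $k$, and
$$
\kappa=k(z_1,\dots,z_s,\eta_1,\dots,\eta_s),\qquad z_j^q+\eta_j^q=1.
$$
Since $1-z_j^q$ is a $q$th power in $k[[z_j]]$, there is an embedding
\begin{equation}
\label{laurent}
\kappa\hookrightarrow k((z_1))\dots((z_s))
\end{equation}
over $k(z_1,\dots,z_s)$.

The next statement is classical.
We include the proof because we use it in positive characteristic.

\begin{lemma}
\label{gonality}
Let $C'\to C$ be a finite morphism of smooth projective irreducible curves over an algebraically closed field, where $C$ is a plane curve of degree $q$.
Then every non-constant function $\varphi$ on $C'$ has degree at least $q-1$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the push-forward to $C$ of the divisor of poles of $\varphi$, so that $\deg\Delta=\deg\varphi$.
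The coefficients of the characteristic polynomial of $\varphi$ over the function field of $C$ have poles bounded by $\Delta$, and one of them is not constant.
So $h^0(C,\Delta)\geq2$.

The canonical bundle of $C$ is $\mathcal{O}(q-3)$, and a subscheme of $\PP^2$ of length at most $q-2$ imposes independent conditions on the forms of degree $q-3$.
If $\deg\Delta\leq q-2$, the Riemann--Roch theorem therefore gives $h^0(C,\Delta)=1$, a contradiction.
\end{proof}

\begin{lemma}
\label{rigid}
Let $\lambda$ be an extension of degree at most $q-2$ of $\kappa$ or of the rational function field $\kappa(\tau)$.
Let $z'\in\lambda^{s+1}$ satisfy $h(z')=0$.
Assume that every polynomial in $\kappa[t]$ which vanishes at $z'$ also vanishes at $z$.
Then $z'=z$.
\end{lemma}

\begin{proof}
By the assumptions, the polynomials in $k[t]$ vanishing at $z'$ are exactly the multiples of $h$.
So there is a $k$-embedding $\iota:\kappa\to\lambda$ with $\iota(z)=z'$.
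(We do not yet know that $\iota$ is the inclusion.)

Suppose that $z'_j$ is transcendental over $\kappa$ for some $j\leq s$.
Then $\lambda$ is an extension of $\kappa(\tau)$.
Let $\bar\kappa$ be an algebraic closure of $\kappa$ and let $\lambda\bar\kappa$ be a composite field.
It has degree at most $q-2$ over $\bar\kappa(\tau)$.
It contains $\bar\kappa(z'_j,\iota(\eta_j))$, which is the function field of the smooth Fermat curve of degree $q$.
This contradicts Lemma \ref{gonality}.

So $z'_1,\dots,z'_s$ are algebraic over $\kappa$.
Since $h$ is monic in $t_{s+1}$, so is $z'_{s+1}$.
For each $j$, the minimal polynomial of $z'_j$ over $\kappa$ has the root $z_j\in\kappa$.
Hence $z'_j=z_j$.
\end{proof}

\subsection{Norm equations}

For a prime $p$, variables $u=(u_0,\dots,u_{p-1})$ and a variable $x$, we write $N_p(x;u)\in\Z[x,u]$ for the norm of $u_0+u_1\theta+\dots+u_{p-1}\theta^{p-1}$ in the $\Z[x,u]$-algebra $\Z[x,u][\theta]/(\theta^p-x)$.
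This polynomial is monic of degree $p$ in $u_0$.
It takes the value $1$ at the tuple $(1,0,\dots,0)$, which we also denote by $1$.

Over a field with a chosen primitive $p$th root of unity, we write $(x,y)_p$ for the symbol algebra of degree $p$.
It depends only on the classes of $x$ and $y$ modulo $p$th powers, and it is split if $y=N_p(x;u)$ for some $u$.
The degree of a central division algebra divides the degree of each of its finite splitting fields.
We refer to \cite{GS} for these facts.

\begin{lemma}
\label{degree}
Assume that $s=2a$.
Let $J$ be a finite set of pairs $(i,p)$, where $1\leq i\leq a$ and $p\neq\ell$ is a prime.
Let $H$ be a valued field with residue field $\kappa$ or $\kappa(\tau)$, and let $H'/H$ be a finite extension.
Assume that for each $(i,p)\in J$ there are $x\in H'$ and $u\in(H')^{\oplus p}$ such that $x$ reduces to $z_{2i-1}$ and $N_p(x;u)$ reduces to $z_{2i}$.
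Then $\prod_{(i,p)\in J}p$ divides $[H':H]$.
\end{lemma}

\begin{proof}
By Hensel's lemma, $H$ contains a primitive $p$th root of unity for each $p\neq\ell$.
We fix such roots and use their residues over $\kappa$.

We claim that
$$
\tilde D=\bigotimes_{(i,p)\in J}(z_{2i-1},z_{2i})_p
$$
is a division algebra over $\kappa$.
Since a tensor product of central division algebras of coprime degrees is a division algebra, we may assume that only one prime $p$ occurs.
Then the factors involve disjoint pairs of variables.
Over the field of Laurent series in \eqref{laurent}, the algebra $\tilde D$ becomes a ring of iterated twisted Laurent series, which is a division ring (see \cite{TW}).
This proves the claim.
A purely transcendental extension does not change the index, so $\tilde D$ remains a division algebra over $\tilde H$.

Choose liftings $\hat z_j\in H$ of the $z_j$ and set $D=\bigotimes_{J}(\hat z_{2i-1},\hat z_{2i})_p$.
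The structure constants of $D$ in its standard basis of monomials reduce to those of $\tilde D$.
A non-zero element of $D$ can be scaled so that the largest absolute value of its coordinates is $1$.
Hence a pair of zero divisors in $D$ would give one in $\tilde D_{\tilde H}$.
So $D$ is a division $H$-algebra of degree $\prod_Jp$.

Let $(i,p)\in J$ and let $x,u$ be as in the statement.
The quotients $x/\hat z_{2i-1}$ and $N_p(x;u)/\hat z_{2i}$ reduce to $1$, so they are $p$th powers in $H'$.
Therefore $H'$ splits $(\hat z_{2i-1},\hat z_{2i})_p$.
Thus $H'$ splits $D$.
\end{proof}

\subsection{The segment of Gauss norms}
\label{segment}

Let $E$ be a valued field.
Let $A\subset E(T)$ be the ring of rational functions without poles at $0$ and $\infty$.
It is a principal ideal domain with two maximal ideals.

For $0<r<\infty$, let $|\cdot|_r$ be the Gauss norm on $E(T)$, given on polynomials by $|\sum c_iT^i|_r=\max|c_i|r^i$.
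For $c\in A$, we also set $|c|_0=|c(0)|$ and $|c|_\infty=|c(\infty)|$.
We get a multiplicative seminorm on $A$ for each $r$ in the compact interval $[0,\infty]$.
For each $c\in A$, the function $r\mapsto|c|_r$ is continuous on this interval.

Let $H_r$ be the completion of $E(T)$ with respect to $|\cdot|_r$ if $0<r<\infty$, and let $H_0=H_\infty=E$.
Each $H_r$ is an $A$-algebra whose absolute value induces $|\cdot|_r$.

The residue field of $H_r$ is either $\tilde E$ or a rational function field $\tilde E(\tau)$.
Indeed, let $0<r<\infty$.
If no positive power of $r$ lies in $|E^\times|$, every non-zero polynomial has a single dominant term and the residue field is $\tilde E$.
Otherwise, let $j\geq1$ be minimal with $r^j=|c|$ for some $c\in E$.
Then the residue $\tau$ of $T^j/c$ is transcendental over $\tilde E$ and generates the residue field.

Now let $B$ be a commutative $A$-algebra which is free of rank $e\geq1$ as a module.
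Let $S_r$ be the set of multiplicative seminorms on $B$ extending $|\cdot|_r$.
These seminorms are induced by the residue fields of the finite $H_r$-algebra $B\otimes_AH_r$.
We write $H(w)$ for the residue field corresponding to $w\in S_r$.
Thus
\begin{equation}
\label{at most e}
[H(w):H_r]\leq e.
\end{equation}
Let $S$ be the set of pairs $(r,w)$ with $w\in S_r$, with the topology induced by the product topology of $[0,\infty]\times\R^B$.

The following lemma is a special case of the fact that a finite flat morphism of Berkovich spaces is open and closed (cf.\ \cite{Berkovich}).

\begin{lemma}
\label{clopen}
A non-empty subset of $S$ which is open and closed projects onto $[0,\infty]$.
\end{lemma}

\begin{proof}
Let $b\in B$ have characteristic polynomial $Y^e+c_1Y^{e-1}+\dots+c_e$ over $A$.
The numbers $w(b)$, $w\in S_r$, are the absolute values of the roots of this polynomial over $H_r$.
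Therefore
$$
M_b(r):=\max_{w\in S_r}w(b)=\max_i|c_i|_r^{1/i}
$$
is a continuous function of $r$.
The set $S$ is closed in the product of $[0,\infty]$ and of the intervals $[0,\max M_b]$, $b\in B$.
So $S$ is compact, and the projection $S\to[0,\infty]$ is closed.
Since $[0,\infty]$ is connected, it remains to show that the projection is open.

Let $O\subset S$ be open and let $(r,w)\in O$.
There is an element of $B\otimes_AH_r$ with image $1$ in $H(w)$ and with image $0$ in the other residue fields.
We approximate it by a fraction $b/c$ with $b\in B$, $c\in A$, $|c|_r\neq0$.
Then $w(b)>w'(b)$ for every $w'\in S_r$ different from $w$.
The set
$$
\{(r',w')\in S\setminus O:\ w'(b)=M_b(r')\}
$$
is closed, so that its projection $\Sigma$ is closed, and $r\notin\Sigma$.
For $r'\notin\Sigma$, a seminorm $w'\in S_{r'}$ with $w'(b)=M_b(r')$ gives a point of $O$.
Hence the projection of $O$ contains a neighbourhood of $r$.
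\end{proof}

\section{Crossing theorem}

The polynomial $h-\ell$ is irreducible over $\Q$, because it is monic in $t_{s+1}$ and its reduction modulo $\ell$ is irreducible.
We write $Z_\ell\subset\A^{s+1}_\Q$ for the hypersurface $h=\ell$.

\begin{thm}[Crossing theorem]
\label{crossing}
Let $X$ be a smooth geometrically integral $\Q$-variety.
Let $g:X\to\A^{s+1}_\Q$ be a morphism which has a section over the generic point of $Z_\ell$.
Let $Y$ be an irreducible complex variety, and assume that
$$
e:=\irr(X_\C\times Y)\leq q-2.
$$
Then there exist a valued field $H$ of characteristic $0$ with residue field $\kappa$ or $\kappa(\tau)$, an extension $H'/H$ of degree at most $e$, and a point $P\in X(H')$ such that $g(P)$ reduces to $z$ and
$$
|\ell|<|h(g(P))|<1.
$$
\end{thm}

\begin{proof}
We may assume that $Y$ is smooth.
We identify $\C$, as an abstract field, with an algebraic closure of $\Q_\ell$.
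The variety $Y$, one of its points, and a rational map of degree $e$ from $X_\C\times Y$ to an affine space $\A^n$ are then defined over a finite extension of $\Q_\ell$.
Let $F$ be the completion of the maximal unramified extension of this field.
It is discretely valued with residue field $k$.
Let $\mathcal{O}$ be its ring of integers and let $\pi$ be a uniformizer.

There are dense affine open subsets $U\subset X_F\times Y$ and $V\subset\A^n_F$ and a finite flat morphism $f:U\to V$ of degree $e$.
We choose a point $v_\infty\in V(F)$.
We also write $g$ for the composition of $g$ with the projection of $X_F\times Y$ to $X$.

\smallskip
We first construct a point of $U$ lying over $z$.
The ring $R=\mathcal{O}[t]/(h-\ell)$ has no $\pi$-torsion, and $R/\pi R=k[t]/(h)$ is a domain.
So the localization of $R$ at $\pi R$ is a discrete valuation ring with residue field $\kappa$.
Let $E$ be the field of fractions of its completion.
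It is a valued field extending $F$, and $\tilde E=\kappa$.

Let $\hat z\in E^{s+1}$ be the image of $t$.
It reduces to $z$ and satisfies $h(\hat z)=\ell$.
Its first $s$ coordinates are algebraically independent over $\Q$, because their residues are algebraically independent over $k$.
So $\hat z$ lies over the generic point of $Z_\ell$.
By the assumption on $g$, and since $Y(F)\neq\emptyset$, it lifts to an $E$-point of $X_F\times Y$.

The variety $(X_F\times Y)_E$ is smooth and irreducible.
By the implicit function theorem, every neighbourhood of this $E$-point, in the topology given by the absolute value, is Zariski dense.
Hence there is a point $P_0\in U(E)$ such that $g(P_0)$ reduces to $z$ and $|h(g(P_0))|=|\ell|$.

\smallskip
Next we join $f(P_0)$ to $v_\infty$.
Let $A\subset E(T)$ be as in \S\ref{segment}.
The tuple
$$
\frac{f(P_0)+Tv_\infty}{1+T}
$$
has entries in $A$.
The morphism $\Spec A\to\A^n_F$ which it defines sends the two closed points $0$ and $\infty$ to $f(P_0)$ and $v_\infty$.
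So it factors through $V$.
Let $B$ be the ring of functions on $U\times_V\Spec A$.
It is a free $A$-module of rank $e$.

Let $S$ be the space associated to $B$ in \S\ref{segment}.
Each $(r,w)\in S$ gives a point $P_w\in U(H(w))$.
Let $b=(b_1,\dots,b_{s+1})\in B^{s+1}$ be the pull-back of the coordinates $t$ under $g$.
Its image in $H(w)^{s+1}$ is $g(P_w)$.
We fix a real number $\rho$ with $|\ell|<\rho<1$ and consider the open subset
$$
I=\big\{(r,w)\in S:\ w(b_j-\hat z_j)<1\text{ for all $j$, and }w(h(b))<\rho\big\}.
$$
The first condition says that $g(P_w)$ reduces to $z$.

The point $P_0$ gives an element of $I$ with $r=0$.
On the other hand, $I$ has no element with $r=\infty$.
Indeed, for $w\in S_\infty$ the point $P_w$ lies in the finite $F$-scheme $f^{-1}(v_\infty)$.
So the coordinates of $g(P_w)$ are algebraic over $F$.
If they are integral, their residues are algebraic over $k$, whereas $z_1$ is not.

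By Lemma \ref{clopen}, the set $I$ is not closed.
Let $(r,w)$ be a point of its closure which is not in $I$.
We set $H=H_r$ and $H'=H(w)$, and we let $P\in X(H')$ be the projection of $P_w$.
By \S\ref{segment}, the residue field of $H$ is $\kappa$ or $\kappa(\tau)$, and $[H':H]\leq e$ by \eqref{at most e}.

\smallskip
It remains to locate $g(P)$.
Passing to the limit, we have $w(b_j-\hat z_j)\leq1$ for all $j$ and $w(h(b))\leq\rho<1$.
So $g(P)$ is integral, and its reduction $z'\in(\tilde H')^{s+1}$ satisfies $h(z')=0$.

Let $G\in\kappa[t]$ be a polynomial vanishing at $z'$.
Lift it to a polynomial $\hat G\in E[t]$ with integral coefficients.
Then $w(\hat G(b))<1$.
This is an open condition on $S$, so that $w'(\hat G(b))<1$ for some $(r',w')\in I$.
Since $g(P_{w'})$ reduces to $z$, it follows that $G(z)=0$.

As $[\tilde H':\tilde H]\leq e\leq q-2$, Lemma \ref{rigid} applies and gives $z'=z$.
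Thus $w(b_j-\hat z_j)<1$ for all $j$.
Since $(r,w)\notin I$, we must have $w(h(b))=\rho$, that is, $|h(g(P))|=\rho$.
\end{proof}

\section{Irrationality theorems}

In this section $s=2a$ is even, and we write
$$
x_i=t_{2i-1},\qquad y_i=t_{2i}\qquad(i=1,\dots,a).
$$

\begin{dfn}
\label{Xd}
Let $d=\prod p^{a_p}\geq2$ be an integer and let $a=\max a_p$.
Take $s=2a$ and $q=d+1$, and let $\ell$ be a prime not dividing $dq$.
Let $h$ be the polynomial \eqref{h}, and set
$$
c_i=y_i+(1-y_i)\,\frac{\ell}{h}\qquad(i=1,\dots,a).
$$
Let $W\subset\A^{s+1}_\Q$ be the open set where $h$ and all the $x_i$ and $c_i$ are invertible.
Let $J$ be the set of pairs $(i,p)$, where $p$ is a prime and $1\leq i\leq a_p$.
For each $(i,p)\in J$, let $u_{i,p}$ be a tuple of $p$ new variables.
We define $X_d$ as the affine $W$-scheme given by the equations
\begin{equation}
\label{equations}
N_p(x_i;u_{i,p})=c_i,\qquad(i,p)\in J.
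\end{equation}
\end{dfn}

\begin{thm}[Irrationality theorem]
\label{main}
The $\Q$-variety $X_d$ is smooth, geometrically integral and unirational, of dimension $1+2\max a_p+\sum a_p(p-1)$.
We have
$$
\irr(X_d)_\C=d\qquad\text{and}\qquad\irr\big((X_d)_\C\times Y\big)\geq d
$$
for every irreducible complex variety $Y$.
In particular, the stable degree of irrationality of $(X_d)_\C$ is $d$.
\end{thm}

\begin{proof}
The projection $g:X_d\to W$ is a torsor under the product of the norm one tori of the \'etale algebras $\mathcal{O}_W[\theta]/(\theta^p-x_i)$, $(i,p)\in J$.
So $X_d$ is smooth and geometrically integral, of dimension $s+1+\sum_J(p-1)$.
This is the dimension stated.

Adjoining a $d$th root of each $x_i$ to $\Q(W)$, we get again a purely transcendental extension of $\Q$.
Over it, each of the above \'etale algebras has a factor of degree $1$.
The corresponding equation \eqref{equations} can be solved for the coordinate on this factor.
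Hence $X_d$ is unirational.

The equation with index $(i,p)$ is monic of degree $p$ in the first variable of the tuple $u_{i,p}$.
Forgetting these first variables, we get a finite flat morphism of degree $\prod_Jp=d$ from $X_d$ onto an open subset of an affine space.
Therefore $\irr(X_d)_\C\leq d$.

It remains to prove the lower bound.
Suppose that
$$
e=\irr\big((X_d)_\C\times Y\big)\leq d-1=q-2
$$
for some $Y$.
At the generic point of $Z_\ell$ we have $h=\ell$, $x_i\neq0$ and $c_i=1$.
So this point lies in $W$, and $u_{i,p}=1$ is a section of $g$ over it.
Let $H$, $H'$ and $P\in X_d(H')$ be given by Theorem \ref{crossing}.

At $P$, the functions $x_i$ and $y_i$ reduce to $z_{2i-1}$ and $z_{2i}$, and $|\ell/h|<1$.
Hence $c_i(P)$ reduces to $z_{2i}$.
By \eqref{equations}, the hypothesis of Lemma \ref{degree} is satisfied.
So $d$ divides $[H':H]$.
This contradicts the inequalities $[H':H]\leq e<d$.
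\end{proof}

\begin{cor}
\label{exponential}
Every positive integer is the degree of irrationality of a smooth projective unirational complex variety.
For every $n\geq1$, there is such a variety of dimension $n$ whose degree of irrationality and stable degree of irrationality are equal to $30^{\lfloor(n-1)/9\rfloor}$.
\end{cor}

\begin{proof}
Both invariants are birational, so that we may pass to smooth projective models.
The first statement follows from Theorem \ref{main}.
For the second one, let $a=\lfloor(n-1)/9\rfloor$.
If $a=0$, take $\PP^n$.
Otherwise let $d=30^a$.
Then $\dim X_d=1+2a+a(1+2+4)=9a+1$, and we take $(X_d)_\C\times\PP^{n-9a-1}$.
\end{proof}

In Theorem \ref{main}, the degree of every closed point on the generic fibre of $g$ is divisible by $d$.
The crossing theorem does not need such a divisibility: it is enough that the points in the region $|\ell|<|h|<1$ have large degrees.
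We use this in the last result.

\begin{thm}
\label{coprime}
For every $a\geq1$, there is a smooth projective complex variety $X$ of dimension $6a+1$ with the following properties:
\begin{itemize}
\item
there are dominant rational maps $\PP^{6a+1}\dashrightarrow X$ of degrees $2^a$ and $3^a$;
\item
$\irr(X\times Y)\geq2^a$ for every irreducible complex variety $Y$.
\end{itemize}
\end{thm}

\begin{proof}
Take $s=2a$ and $q=2^a+1$, and let $\ell$ be a prime not dividing $6q$.
Let $W\subset\A^{s+1}_\Q$ be the open set where $h$ and all the $x_i$, $y_i$, $1-y_i$ are invertible.
For $i=1,\dots,a$, let $u_i$ and $v_i$ be tuples of $2$ and of $3$ new variables.
Let $X'$ be the affine $W$-scheme given by the equations
\begin{equation}
\label{equations2}
\big(N_2(x_i;u_i)-y_i\big)\big(N_3(x_i;v_i)-y_i\big)=(1-y_i)^2\,\frac{\ell}{h},\qquad i=1,\dots,a.
\end{equation}

Over a geometric point of $W$, a linear change of variables brings each equation to the form
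$$
(\alpha_1\alpha_2-y)Q=c,\qquad Q=\beta_1\beta_2\beta_3-y,\qquad y,c\neq0.
$$
This equation is linear in $\alpha_1$, and its coefficients $\alpha_2Q$ and $yQ+c$ are coprime.
So it defines an integral hypersurface in $\A^5$.
Thus $X'\to W$ is a fibre product of flat families of geometrically integral hypersurfaces.
Consequently $X'$ is geometrically integral of dimension $(2a+1)+4a$.
We let $X$ be a smooth projective model of $X'_\C$.

Adjoin the square roots of the $x_i$ to $\C(W)$.
We get a purely transcendental extension of $\C$ over which each equation \eqref{equations2} can be solved for its variable $\alpha_1$.
This gives a rational variety mapping to $X$ with degree $2^a$.
Adjoining the cube roots instead and solving for the variables $\beta_1$, we get a rational variety mapping to $X$ with degree $3^a$.

Over the generic point of $Z_\ell$, the equations have the solution $u_i=1$, $v_i=1$.
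It lies in the smooth locus of $X'$, because there the derivative of the $i$th equation with respect to the first variable of $u_i$ is $2(1-y_i)\neq0$.
Suppose that $e=\irr(X\times Y)\leq2^a-1=q-2$.
Let $H$, $H'$ and $P$ be given by Theorem \ref{crossing}, applied to the smooth locus of $X'$.

At $P$, the right-hand side of each equation \eqref{equations2} has absolute value less than $1$.
So the same holds for one of the two factors on the left.
In other words, for each $i$ at least one of $N_2(x_i;u_i)$ and $N_3(x_i;v_i)$ reduces to $z_{2i}$.
Let $p_i\in\{2,3\}$ be the index of such a norm.
By Lemma \ref{degree}, the product $p_1\cdots p_a$ divides $[H':H]$.
Hence $2^a\leq[H':H]\leq e$, a contradiction.
\end{proof}

\begin{rem}
Over any extension of $\C$, the group of zero-cycles of degree $0$ on a smooth projective variety, modulo rational equivalence, is killed by the degree of each unirational parametrization.
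So the variety $X$ of Theorem \ref{coprime} has universally trivial group $\CH_0$.
Equivalently, it has an integral decomposition of the diagonal (see \cite{CTP}).
\end{rem}

\end{document}
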